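\documentclass[12pt]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\BS}{\operatorname{BS}}
\newcommand{\rel}{\operatorname{rel}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\title[Mel'nikov's Surface Group Conjecture]{Mel'nikov's Surface Group Conjecture for groups with any number of generators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
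Mel'nikov's Surface Group Conjecture predicts that an infinite residually finite group whose finite-index subgroups are all one-relator is free, a surface group, or a solvable Baumslag--Solitar group. We prove the conjecture, and show that residual finiteness is not needed unless the group is two-generated. More generally, we prove that in every other infinite residually finite one-relator group the finite-index subgroups require unboundedly many relators.
\end{abstract}
\maketitle

\section{Introduction}

A finite cover of a closed surface is a closed surface, so every finite-index subgroup of a surface group can be defined by a single relator. Ando\v{z}ski\u{\i} \cite{And73} used the corresponding property of pro-$p$ groups to characterise Demushkin groups, and in 1980 Mel'nikov asked for a discrete counterpart \cite[Problem 7.36]{KM}. We use the terminology of Gardam--Kielak--Logan \cite{GKL23}. In particular, a \emph{surface group} is the fundamental group of a closed aspherical surface.

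\begin{dfn}[Mel'nikov group]
A group is \emph{Mel'nikov} if it is infinite and not free, and each of its finite-index subgroups, the group itself included, has a presentation with one relator.
\end{dfn}

Besides surface groups, the solvable Baumslag--Solitar groups $\BS(1,m)=\langle a,s\mid sas^{-1}=a^m\rangle$, $m\neq0$, are Mel'nikov. Ciobanu--Fine--Rosenberger \cite{CFR13} amended Mel'nikov's question accordingly.

\begin{conjecture}[Surface Group Conjecture A]\label{conj:A}
The only residually finite Mel'nikov groups are the surface groups and the groups $\BS(1,m)$.
\end{conjecture}

Gardam--Kielak--Logan \cite[Theorem 1.5]{GKL23} proved this for two-generated groups, along with the two-generator case of two companion conjectures about groups whose infinite-index subgroups are free. Wilton \cite[Theorem D]{Wil24} has since proved both companions in general. For Conjecture~\ref{conj:A} itself, the strongest earlier result is due to Jaikin-Zapirain--Morales \cite[Theorem D]{JM23}. They showed that a residually finite Mel'nikov group $G$ with at least three generators is \emph{$2$-free}, meaning that its two-generated subgroups are free, and that $G$ is a surface group provided that $H^2(G';\Z)\neq0$ for some finite-index subgroup $G'$. We settle the conjecture in full, and remove residual finiteness outside the two-generator case.

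\begin{theorem}\label{thm:main}
Conjecture~\ref{conj:A} holds. Moreover, every Mel'nikov group that is not two-generated is a surface group, whether or not it is assumed to be residually finite.
\end{theorem}

In fact it makes no difference if one relator is replaced by any fixed number of relators. Write $\rel(G)$ for the least number of relators in a presentation of $G$, on any generating set.

\begin{theorem}\label{thm:bounded}
Let $G$ be an infinite residually finite one-relator group. Then $\rel(G')$ is bounded, as $G'$ ranges over the finite-index subgroups of $G$, if and only if $G$ is free, a surface group, or $\BS(1,m)$ for some $m\neq 0$.
\end{theorem}

Both theorems rest on a result that is not specific to one-relator groups. Say that $G$ has \emph{linear relator growth} if some finite-index subgroup of $G$ admits an epimorphism $\phi$ to $\Z$ with $\rel(\phi^{-1}(n\Z))\geqslant n$ for all $n\geqslant1$.

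\begin{theorem}\label{thm:hyperbolic}
Let $G$ be a torsion-free hyperbolic group that is virtually the fundamental group of a compact non-positively curved cube complex. Then $G$ is free, a surface group, or has linear relator growth.
\end{theorem}

The usual way to bound $\rel$ from below is to find second homology with finite or rational coefficients. We do not know whether the groups in Theorem~\ref{thm:hyperbolic} virtually have any, and the proof avoids this question. We show instead that a group which retracts onto a free product $K$ of $n$ finitely presented groups of cohomological dimension $2$ needs at least $n$ relators (Theorem~\ref{thm:retract}). The obstruction is the number of generators of the module $H^2(K;\Q K)$, which is controlled by a form of Grushko's theorem for modules that goes back to Bergman \cite{Ber74}. Wilton's one-ended subgroups \cite{Wil24} supply the free factors, and the work of Agol and Haglund--Wise supplies the retractions.

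We will use the following standard facts without further comment. Let $G=F/\ncl{w}$ with $F$ free and $w\neq1$. Then $G$ is torsion-free exactly when $w$ is not a proper power. In that case the presentation complex is aspherical \cite{Lyn50,LS01}, so $G$ has cohomological dimension at most $2$, and $\chi(G)=2-\rk F$ when $F$ is finitely generated. A torsion-free one-relator group without non-abelian free subgroups is cyclic or some $\BS(1,m)$; see the proof of \cite[Theorem 2.7]{GKL23}. Finitely generated groups of cohomological dimension $1$ are free, as are finitely generated torsion-free virtually free groups \cite{Sta68}. A torsion-free group that is virtually a surface group is a surface group \cite{Ker83}. Finally, $\rel(G)\geqslant\dim H_2(G;\F_p)$ for every group $G$ and prime $p$.

\section{Groups with any number of generators}

This section contains the proofs of Theorems~\ref{thm:hyperbolic} and~\ref{thm:main}.

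\subsection{Free products as retracts}

We begin with Grushko's theorem for modules. It can be extracted from Bergman's theory of modules over coproducts of rings \cite{Ber74}, and we make no claim to the statement. We give a direct proof, which combines Higman's linearisation trick with a linear version of Stallings' proof of Grushko's theorem.

Let $H$ be a group. A $\Q H$-module $P$ is \emph{stably free} if $P\oplus(\Q H)^a\cong(\Q H)^b$ for some integers $a,b\geqslant0$. Its \emph{rank} is $\rk P=b-a=\dim_\Q (P\otimes_{\Q H}\Q)$. Kaplansky \cite{Kap69} proved that every surjective endomorphism of $(\Q H)^b$ is injective. If $b\leqslant a$, then projecting onto $b$ of the $a$ free summands gives such an endomorphism whose kernel contains $P$. Hence \emph{a non-zero stably free module has rank at least $1$}.

\begin{proposition}\label{prop:grushko}
Let $K=H_1*\dots*H_n$, and put $R=\Q K$ and $R_i=\Q H_i$. For each $i$ let $M_i$ be a non-zero right $R_i$-module. Then the right $R$-module
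\[
M=\bigoplus_{i=1}^n M_i\otimes_{R_i}R
\]
cannot be generated by fewer than $n$ elements.
\end{proposition}

\begin{proof}
For a finite-dimensional $\Q$-vector space $E$, put
\[
M_E=M\oplus(E\otimes_\Q R),\qquad M_{i,E}=M_i\oplus(E\otimes_\Q R_i).
\]
As $R$ is free over $R_i$ on a basis containing $1$, we have inclusions $E\subseteq M_{i,E}\subseteq M_E$. If $V$ is an $R$-module, then any family of $R_i$-homomorphisms $M_{i,E}\to V$ that agree on $E$ extends to an $R$-homomorphism $M_E\to V$.

A \emph{system} consists of such a space $E$, stably free $R_i$-modules $P_i$, and $R_i$-homomorphisms $f_i\colon P_i\to M_{i,E}$ whose images together generate $M_E$ over $R$. Its \emph{weight} is $\sum_i\rk P_i-\dim E$.

Suppose that $M$ is generated by $r$ elements. We first construct a system of weight $r$. Write each generator as a finite sum of terms $xh_1\cdots h_\ell$, with $x\in\bigcup_iM_i$ and $h_j\in\bigcup_iH_i$. For each occurrence $\tau$ of a term introduce symbols $e_{\tau,0},\dots,e_{\tau,\ell}$, and let $E$ have all of these symbols as a basis. Consider the $\dim E$ elements
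\begin{equation}\label{eq:linear}
e_{\tau,0}-x,\qquad e_{\tau,j}-e_{\tau,j-1}h_j\quad(1\leqslant j\leqslant\ell),
\end{equation}
together with one further element for each of the $r$ generators, namely the sum of the last symbols $e_{\tau,\ell}$ of its terms. Modulo the submodule generated by \eqref{eq:linear} we have $e_{\tau,j}\equiv xh_1\cdots h_j$. So every symbol is congruent to an element of $M$, and the $r$ further elements are congruent to the generators of $M$. Thus our $r+\dim E$ elements generate $M_E$. Each of them lies in some $M_{i,E}$. Assign it to one such $i$, and let $P_i$ be free on the elements assigned to $i$. This gives a system of weight $r$.

Now take a system of weight $r$ with $\dim E$ as small as possible. We claim that $f_i(P_i)\cap E=0$ for every $i$. Suppose instead that $f_i(p)=e$ for some non-zero $e\in E$. A linear functional on $E$ sending $e$ to $1$ extends to an $R_i$-homomorphism $M_{i,E}\to R_i$, and its composite with $f_i$ sends $p$ to $1$. Therefore $P_i=pR_i\oplus P_i'$ with $pR_i\cong R_i$, and $P_i'$ is stably free of rank $\rk P_i-1$. Replace $E$ by $E/\Q e$ and $P_i$ by $P_i'$, and compose every $f_j$ with the quotient map $M_E\to M_{E/\Q e}$. This map kills $f_i(pR_i)$, so the images still generate. The new system has weight $r$ and a smaller space $E$, which proves the claim.

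By the claim, $E$ embeds in each quotient $\overline M_i=M_{i,E}/f_i(P_i)$. Adding trivial $H_i$-modules as direct summands, we embed each $\overline M_i$ in an $R_i$-module $V_i$ in such a way that all the $V_i$ have the same infinite dimension over $\Q$. Since $E$ is finite-dimensional, we may identify all the $V_i$ with a single vector space $V$ by linear isomorphisms that agree on $E$. Every $H_i$ now acts on $V$, and so the free product $K$ does too. The maps $M_{i,E}\to\overline M_i\subseteq V$ agree on $E$, and hence extend to an $R$-homomorphism $M_E\to V$. This homomorphism kills every $f_i(P_i)$, so it is zero.

It follows that $\overline M_i=0$ for all $i$. Thus $E=0$, and each $P_i$ surjects onto $M_i\neq0$. We conclude that $r=\sum_i\rk P_i\geqslant n$.
\end{proof}

We now convert this into a bound on the number of relators.

\begin{theorem}\label{thm:retract}
Let $H_1,\dots,H_n$ be finitely presented groups of cohomological dimension $2$. If a group $G$ retracts onto a subgroup $K\cong H_1*\dots*H_n$, then $\rel(G)\geqslant n$.
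\end{theorem}

\begin{proof}
Keep the notation $R=\Q K$ and $R_i=\Q H_i$, and consider the right $R_i$-module $M_i=H^2(H_i;R_i)$. The trivial $R_i$-module $\Q$ has a resolution of length $2$ by finitely generated projective modules. Hence there is an isomorphism
\[
H^2(H_i;V)\cong M_i\otimes_{R_i}V,
\]
natural in the left $R_i$-module $V$; see \cite[Proposition VIII.6.8]{Bro82}. If $M_i$ were zero, then $H_i$ would have cohomological dimension at most $1$ over $\Q$. By Dunwoody's theorem \cite{Dun79} it would act on a tree with finite stabilisers, and being torsion-free it would be free. So $M_i\neq0$. The Mayer--Vietoris sequence now gives isomorphisms of right $R$-modules
\[
H^2(K;R)\cong\bigoplus_iH^2(H_i;R)\cong\bigoplus_iM_i\otimes_{R_i}R .
\]
By Proposition~\ref{prop:grushko}, this module needs at least $n$ generators.

Suppose that $G$ has a presentation with $r<\infty$ relators. Then $\Q$ has a free $\Q G$-resolution $C_\bullet$ with $C_2$ of rank $r$. It also has a projective $R$-resolution $D_\bullet$ with $D_3=0$. Regard $R$ as a left $G$-module through the retraction. The retraction and the inclusion induce right $R$-linear cochain maps
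\[
\Hom_K(D_\bullet,R)\to\Hom_G(C_\bullet,R)\to\Hom_K(D_\bullet,R)
\]
whose composite induces the identity on $H^2(K;R)$. As $D_3=0$, every element of $\Hom_K(D_2,R)$ is a cocycle. So we obtain a homomorphism of right $R$-modules
\[
R^r\cong\Hom_G(C_2,R)\to\Hom_K(D_2,R)\to H^2(K;R),
\]
and it is surjective. Therefore $r\geqslant n$.
\end{proof}

\begin{corollary}\label{cor:growth}
Let $H$ be a finitely presented group of cohomological dimension $2$. If a finite-index subgroup of $G$ retracts onto a subgroup isomorphic to $H*\Z$, then $G$ has linear relator growth.
\end{corollary}

\begin{proof}
Let $\rho\colon G_1\to H*\langle g\rangle$ be the retraction, and let $\phi\colon G_1\to\Z$ be $\rho$ followed by the map that kills $H$ and sends $g$ to $1$. Then $\rho$ restricts to a retraction of $\phi^{-1}(n\Z)$ onto
\[
H*gHg^{-1}*\dots*g^{n-1}Hg^{1-n}*\langle g^n\rangle .
\]
Kill the last factor and apply Theorem~\ref{thm:retract}.
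\end{proof}

\subsection{Hyperbolic groups}

To apply Corollary~\ref{cor:growth} we need the following results.

\begin{theorem}\label{thm:inputs}
Let $X$ be a compact connected non-positively curved cube complex such that $G=\pi_1X$ is hyperbolic.
\begin{enumerate}
\item \textup{(Agol \cite[Theorem 1.1]{Ago13})} Some finite cover of $X$ is special.
\item \textup{(Wilton \cite[Theorem A]{Wil24})} If $G$ is neither free nor a surface group, then it has a one-ended quasiconvex subgroup of infinite index.
\item \textup{(Haglund \cite[Theorem H]{Hag08})} Every quasiconvex subgroup of $G$ acts cocompactly on a convex subcomplex of the universal cover of $X$.
\item \textup{(Arzhantseva \cite[Theorem 1]{Arz01})} If $G$ is non-elementary and $H$ is a quasiconvex subgroup of infinite index, then there is $g\neq1$ such that $\langle H,g\rangle=H*\langle g\rangle$ and this subgroup is quasiconvex.
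\item \textup{(Haglund--Wise \cite[Proposition 6.5 and the proof of Theorem 7.3]{HW08})} If $X$ is special, then every quasiconvex subgroup of $G$ is a retract of a finite-index subgroup.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:hyperbolic}]
Suppose that $G$ is neither free nor a surface group. As $G$ is torsion-free, the same is true of its finite-index subgroups. So by (1) we may assume that $G=\pi_1X$ with $X$ compact and special. By (2) and (3) there is a local isometry $Y\to X$, where $Y$ is a compact connected cube complex and $\pi_1Y$ is one-ended and of infinite index in $G$.

Among the connected locally convex subcomplexes of $Y$ with non-free fundamental group, choose one, $Z$, with the fewest cells. Put $H=\pi_1Z$. Since $Z\to X$ is a local isometry, $H$ is a quasiconvex subgroup of $G$, and the hyperplanes of $Z$ are embedded and two-sided. The index of $H$ is infinite, as $H$ is conjugate into $\pi_1Y$.

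Cut $Z$ along a hyperplane by removing its open carrier. The one or two remaining components are locally convex and have fewer cells than $Z$, so their fundamental groups are free. Hence $H$ is an amalgam or an HNN extension of free groups, and has cohomological dimension at most $2$. It is finitely presented and not free, so its dimension is exactly $2$.

The group $G$ is non-elementary, since it has a one-ended subgroup. By (4) it has a quasiconvex subgroup $H*\langle g\rangle\cong H*\Z$, which by (5) is a retract of a finite-index subgroup. Corollary~\ref{cor:growth} finishes the proof.
\end{proof}

\subsection{Mel'nikov groups}

First we dispose of torsion and of infinite generation. For Mel'nikov groups, torsion was already excluded in \cite[Proposition 2.6]{GKL23}.

\begin{lemma}\label{lem:torsion}
Let $G=F/\ncl{w}$ be infinite and not free. If $G$ has torsion, or is not finitely generated, then it has linear relator growth.
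\end{lemma}

\begin{proof}
Suppose that $w=u^k$, where $k\geqslant2$ and $u$ is not a proper power, and let $p$ be a prime dividing $k$. As $G$ is infinite, $\rk F\geqslant2$ and there is an epimorphism $\phi\colon G\to\Z$. It kills the torsion element $u$. Let $X_n$ be the cover of the presentation complex $X$ corresponding to $\phi^{-1}(n\Z)$. It has $n$ two-cells, each attached along a $k$th power, so $H_2(X_n;\F_p)=\F_p^n$. By Lyndon's Identity Theorem \cite{Lyn50}, the $G$-module $\pi_2X$ is generated by $(1-u)c$, where $c$ is a two-cell of the universal cover. Since $u$ acts trivially on the regular cover $X_n$, the map $\pi_2X_n\to H_2(X_n;\F_p)$ is zero. Thus $H_2(\phi^{-1}(n\Z);\F_p)=\F_p^n$, as required.

If $G$ is torsion-free and not finitely generated, then it is the free product of a free group of infinite rank and a finitely generated non-free one-relator group $H$. So $G$ retracts onto $H*\Z$, and Corollary~\ref{cor:growth} applies.
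\end{proof}

The remaining groups are divided into two classes by the following theorem.

\begin{theorem}\label{thm:dichotomy}
Let $G=F/\ncl{w}$ be a finitely generated torsion-free one-relator group.
\begin{enumerate}
\item \textup{(Linton \cite{Lin25}, with \cite[Theorems 1.3 and 1.5]{LW22})} If $G$ is $2$-free, then it is hyperbolic and virtually the fundamental group of a compact special cube complex.
\item \textup{(Louder--Wilton \cite[Theorem 1.5, Corollary 1.10 and Section 6]{LW22})} If $G$ is not $2$-free, then there is a subgroup $N\leqslant F$ of rank $2$ containing $w$ such that $P=N/\ncl{w}_N$ embeds in $G$ under the natural map, and every non-free two-generated subgroup of $G$ is conjugate into $P$.
\end{enumerate}
\end{theorem}

In case (2) we call $P$ the \emph{peripheral subgroup}; it is not free. If $\rk F\geqslant3$, then some epimorphism $F\to\Z$ kills $N$, and it descends to an epimorphism $G\to\Z$ that kills $P$.

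\begin{lemma}\label{lem:shift}
Let $G$ be a finitely generated one-relator group, let $\phi\colon G\to\Z$ be an epimorphism, and let $S\leqslant\ker\phi$ be finitely generated. If $hSh^{-1}\leqslant S$ for some $h$ with $\phi(h)\neq0$, then $S$ is free.
\end{lemma}

\begin{proof}
Replacing $\phi$ by $-\phi$ if necessary, assume that $\phi(h)>0$. Choose a basis of the free group of which one element $t$ has $\phi(t)=1$ and the others lie in $K=\ker\phi$. Magnus rewriting and the Freiheitssatz \cite[Section IV.5]{LS01} express $G$ as an HNN extension of a subgroup $L\leqslant K$, with stable letter $t$ and free associated subgroups. Let $K_{\leqslant j}$ and $K_{>j}$ be generated by the subgroups $t^iLt^{-i}$ with $i\leqslant j$ and $i>j$ respectively. For every $j$, the group $K$ is an amalgam of $K_{\leqslant j}$ and $K_{>j}$ over a free group.

Choose $c>0$ with $S\leqslant K_{\leqslant c}\cap K_{>-c}$, and put $S'=h^{2c}Sh^{-2c}$. Then $S'\leqslant S\leqslant K_{\leqslant c}$. As $h^{2c}\in Kt^{2c\phi(h)}$, the group $S'$ is also conjugate in $K$ into $K_{>-c+2c\phi(h)}\leqslant K_{>c}$. So $S'$ fixes vertices of both types in the Bass--Serre tree of the amalgam of $K_{\leqslant c}$ and $K_{>c}$, and therefore fixes an edge. Hence $S\cong S'$ is free.
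\end{proof}

Jaikin-Zapirain--Morales \cite{JM23} proved that residually finite Mel'nikov groups with at least three generators are $2$-free, and they report that Linton can do so without residual finiteness. We know of no written account of his argument, so we give a proof. It uses a single subgroup of index two.

\begin{proposition}\label{prop:2free}
Let $G=F/\ncl{w}$ be torsion-free, with $3\leqslant\rk F<\infty$. If every subgroup of index $2$ in $G$ is a one-relator group, then $G$ is $2$-free.
\end{proposition}

\begin{proof}
Suppose not. Let $P$ be the peripheral subgroup, let $\phi\colon G\to\Z$ be an epimorphism that kills $P$, and pick $t$ with $\phi(t)=1$. The subgroup $G'=\phi^{-1}(2\Z)$ is a finitely generated torsion-free one-relator group. It contains the non-free two-generated groups $P$ and $tPt^{-1}$, and so has a peripheral subgroup $P'$ of its own. There are $u,v\in G'$ with
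\[
uPu^{-1}\leqslant P'\quad\text{and}\quad (vt)P(vt)^{-1}\leqslant P'.
\]
In turn $P'$ is a non-free two-generated subgroup of $G$, so $gP'g^{-1}\leqslant P$ for some $g\in G$. Both $gu$ and $gvt$ now conjugate $P$ into itself, and one of $\phi(gu)$ and $\phi(gvt)$ is odd. By Lemma~\ref{lem:shift}, $P$ is free, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G=F/\ncl{w}$ be a Mel'nikov group. It does not have linear relator growth, so by Lemma~\ref{lem:torsion} it is finitely generated and torsion-free.

Suppose that $G$ is not two-generated, so that $\rk F\geqslant3$. By Proposition~\ref{prop:2free} it is $2$-free, and then Theorem~\ref{thm:dichotomy}(1) shows that Theorem~\ref{thm:hyperbolic} applies. As $G$ is not free, it is a surface group.

If $G$ is two-generated and residually finite, then it is some $\BS(1,m)$ by \cite[Theorem 2.7]{GKL23}.
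\end{proof}

\section{Connections}

We now prove Theorem~\ref{thm:bounded}, and then describe what is left open.

\subsection{Boundedly many relators}

Proposition~\ref{prop:2free} depends on finite-index subgroups having exactly one relator, so we need a substitute for it. The analysis of Sylow subgroups below is borrowed from the proof of $2$-freeness in \cite{JM23}.

\begin{proposition}\label{prop:peripheral}
Let $G=F/\ncl{w}$ be torsion-free and residually finite, with $3\leqslant\rk F<\infty$. If $G$ is not $2$-free, then it has linear relator growth.
\end{proposition}

\begin{proof}
Let $P=N/\ncl{w}_N$ be the peripheral subgroup. We claim that $H_2(P\cap G_1;\F_p)\neq0$ for some finite-index subgroup $G_1\leqslant G$ and some prime $p$.

Suppose not. Every subgroup $P\cap G_1$ is the fundamental group of a finite aspherical $2$-complex of Euler characteristic zero. So $\dim H_1(P\cap G_1;\F_p)=1$ for all $p$, and therefore
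\begin{equation}\label{eq:H1}
H_1(P\cap G_1;\Z)\cong\Z\quad\text{for every finite-index }G_1\leqslant G .
\end{equation}
Let $q$ be a homomorphism from $G$ to a finite group, and let $S$ be a Sylow subgroup of $q(P)$. Applying \eqref{eq:H1} to $G_1=q^{-1}(S)$, we see that $S$ has cyclic abelianisation, and so is cyclic. A finite group whose Sylow subgroups are cyclic is metacyclic \cite[10.1.10]{Rob96}. As $G$ is residually finite, $P$ is therefore metabelian, and hence $P\cong\BS(1,m)$. Its abelianisation is $\Z\oplus\Z/(m-1)$, so \eqref{eq:H1} forces $m=2$.

Write $P=\Z[\frac12]\rtimes\langle s\rangle$, and choose $q$ so that $q(P)$ is non-abelian. Then $P_1=P\cap\ker q$ projects onto $\langle s^j\rangle$ for some $j\geqslant2$, since otherwise $q(P)$ would be a quotient of $\Z[\frac12]$. Also, $P_1$ meets $\Z[\frac12]$ in a non-zero ideal. Thus $P_1\cong\BS(1,2^j)$, whose abelianisation $\Z\oplus\Z/(2^j-1)$ contradicts \eqref{eq:H1}. This proves the claim.

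Fix $G_1$ and $p$ as in the claim. Restricting and rescaling an epimorphism $G\to\Z$ that kills $P$, we obtain an epimorphism $\phi\colon G_1\to\Z$ that kills $P\cap G_1$. Put $G_n=\phi^{-1}(n\Z)$.

The presentations of $P$ and $G$ are aspherical and have the same relator. So for any right $G$-module $V$, the inclusion $P\to G$ induces the identity map $V\to V$ on cellular $2$-chains, and $H_2(P;V)\to H_2(G;V)$ is injective. Taking $V=\F_p[G_n\backslash G]$ and using Shapiro's lemma, we get an injection
\[
\bigoplus_{G_nxP}H_2(P\cap x^{-1}G_nx;\F_p)\hookrightarrow H_2(G_n;\F_p),
\]
where the sum is over double cosets. Pick $g\in G_1$ with $\phi(g)=1$. The double cosets $G_ng^iP$ with $0\leqslant i<n$ are distinct, because $\phi$ kills $P\cap G_1$. For each of them $P\cap g^{-i}G_ng^i=P\cap G_1$. Hence $\rel(G_n)\geqslant\dim H_2(G_n;\F_p)\geqslant n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounded}]
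Each of the three listed classes is closed under passing to finite-index subgroups, and its members have at most one relator.

Conversely, suppose that $G=F/\ncl{w}$ is not free and that $\rel(G')\leqslant r$ for all finite-index subgroups $G'$. By Lemma~\ref{lem:torsion}, $G$ is torsion-free and $2\leqslant\rk F<\infty$. If $\rk F\geqslant3$, then $G$ is $2$-free by Proposition~\ref{prop:peripheral}, and is a surface group by Theorems~\ref{thm:dichotomy}(1) and~\ref{thm:hyperbolic}.

If $\rk F=2$, we argue as in \cite[Theorem 2.7]{GKL23}. Every finite-index subgroup $G'$ has Euler characteristic zero, so its Betti numbers satisfy $b_1(G')-b_2(G')=1$. This difference bounds the deficiency of every presentation of $G'$, and so $G'$ is generated by $r+1$ elements. Mann--Segal \cite[Theorem A]{MS90} proved that a finitely generated residually finite group whose finite-index subgroups need boundedly many generators is virtually solvable. Thus $G$ has no non-abelian free subgroup, and is some $\BS(1,m)$.
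\end{proof}

\subsection{Residual finiteness}

By Theorem~\ref{thm:main}, classifying all Mel'nikov groups comes down to the following question, which is implicit in \cite{GKL23,JM23}. We have not been able to answer it.

\begin{question}
Is every two-generated Mel'nikov group residually finite?
\end{question}

The method of Corollary~\ref{cor:growth} cannot help here. A group that virtually retracts onto $H*\Z$, with $H$ a non-trivial subgroup of a torsion-free one-relator group, has finite-index subgroups needing arbitrarily many generators, whereas those of a two-generated Mel'nikov group are all two-generated. Two recent preprints \cite{OAI26a,OAI26b}, which we have not used, state that finitely generated one-relator groups without Baumslag--Solitar subgroups are hyperbolic and virtually special. Granting them, any counterexample must contain a Baumslag--Solitar subgroup.

\end{document}
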